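\documentclass[12pt,fleqn]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{fact}[definition]{Fact}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\it Proof.}]}{~\hfill$\Box$\endtrivlist}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Lie}{{\rm Lie}\,}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\mon}{{\rm mon}}

\begin{document}

\title{The universal differential Galois group of a curve\\ and its decomposition groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
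\maketitle

{\bf Abstract}. \begin{footnotesize} Let $K$ be a function field in one variable over any algebraically closed field $C$ of characteristic 0. The universal differential Galois group of $K$, together with all its decomposition groups, is described by explicit generators and one relation. Equivalently, there is a Riemann--Hilbert correspondence over $C$, for instance over $\Qb$, which allows irregular singularities and respects the formal structure at every place. The proof uses the local--global space $lgl(M)$ of a differential module and the theorems of Ax and Gelfond--Schneider.\end{footnotesize}

\section{Introduction}

Let $X$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $C$ of characteristic 0, with function field $K$. The absolute Galois group of $K$ is known together with its inertia groups. By Riemann's existence theorem it has $2g$ generators, one more generator for each place, and one relation.

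We consider the same question for the Galois group $G_{K,\partial}$ of the category ${\rm Diff}_K$ of all differential modules over $K$. Each completion $K_v\cong C((t))$ gives a decomposition group $G_{K_v,\partial}\rightarrow G_{K,\partial}$, whose structure is known. The position of these groups in $G_{K,\partial}$ governs the local--global problems for linear differential equations. Van der Put and Reversat [vdP-R] showed this for the inhomogeneous equation $\partial y=f$ in a module $M$ with solution space $V$. The locally solvable equations, modulo the solvable ones, form the space
\[ lgl(M)=\ker \big(H^1(G_{K,\partial},V)\rightarrow \oplus _vH^1(G_{K_v,\partial},V)\big).\]
They point out that $G_{K,\partial}$ itself is not understood. Our aim is to determine it, with all its decomposition groups.

A {\it Stokes structure} ${\bf s}$ on a vector space over $C$ consists of a formal part (a grading by exponential factors and a formal monodromy) and of Stokes maps. It has a monodromy $\mon ({\bf s})$. The definitions are in Section 2. Order the places of $K$ in any way. Let ${\rm Sto}$ be the category of the finite dimensional $C$-vector spaces $V$ provided with $A_1,B_1,\dots ,A_g,B_g\in {\rm GL}(V)$ and with a Stokes structure ${\bf s}_v$ for each place $v$, trivial for almost all $v$, such that
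\begin{equation}\label{rel}
[A_1,B_1]\cdots [A_g,B_g]\cdot \prod _v\mon ({\bf s}_v)=1 .
\end{equation}

\begin{theorem}\label{main}
There is an equivalence of $C$-linear tensor categories $\Phi :{\rm Diff}_K\rightarrow {\rm Sto}$ with the following property. For every place $v$, the formal structure of $K_v\otimes M$ and the formal part of the $v$th Stokes structure of $\Phi (M)$ are isomorphic, as tensor functors of $M$.
\end{theorem}

For $C=\CC$ and a fixed finite set of singular points, such an equivalence is given by monodromy and Stokes matrices (Fact \ref{RH}). That construction does not descend to subfields: the equation $zy'=\sqrt{2}\,y$ has transcendental monodromy. Moreover $G_{K,\partial}$, unlike the ordinary Galois group, is not compatible with extension of the constants.

For arbitrary $C$, Feng and Wibmer [F-W], after [BHHW], proved Matzat's conjecture that $G_{K,\partial}$ is a free proalgebraic group. This describes the abstract group. It is the same for all $K$, and so it does not see singular points, decomposition groups or $lgl(M)$. Wibmer [W1] determined the group of the regular singular equations over $\CC (z)$. Serafini and Wibmer [S-W] solved the regular singular inverse problem over $C(z)$ with prescribed singular points. The comparison, over algebraically closed fields, of the regular singular fundamental group with the proalgebraic completion of the topological one is the subject of the recent paper of Bell and Wibmer [B-W], which uses a Gasch\"utz lemma and embedding problems. We claim no priority for that abstract comparison. The new points of Theorem \ref{main} are the irregular singularities and the simultaneous control of all decomposition groups.

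The further results are:\\
* A uniqueness theorem: a group with the cohomology of $G_{K,\partial}$ is determined by its reductive quotient and the dimensions of the spaces $lgl$,\\
* The group $G_{K,\partial}$ with its decomposition groups depends exactly on $C$ and the genus,\\
* The inverse problem with prescribed formal behaviour at {\it all} places is reduced, for every $C$, to solving (\ref{rel}),\\
* Every automorphism of the abstract group $C^*$, acting on local monodromy, is induced by a tensor autoequivalence of the local systems on a punctured surface. This gives a symmetry of the Deligne--Simpson problem for every linear algebraic group.

\medskip
The equivalence $\Phi$ is not canonical, and varieties of higher dimension are not treated. The proof matches the two groups layer by layer: the unipotent radical in Section 4, the components and the tori in Section 5, and the semisimple factors in Section 6.

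\section{Formal structures and Stokes structures}

A {\it group} is an affine group scheme over $C$ and its modules have finite dimension. The words reductive and unipotent are used for projective limits as well, and reductive groups need not be connected. A surjection of groups is surjective on $C$-valued points [W2]. We write $D(A)$ for the diagonalizable group with character group $A$.

The groups $C/\ZZ$ and $C^*$ are divisible, with torsion $\QQ /\ZZ$ and rank $|C|$. We fix any isomorphism $e:C/\ZZ \rightarrow C^*$. The cyclotomic subfield $\QQ ^{ab}$ of $C$ is identified with a subfield of $\CC$ by $e(a)\mapsto e^{2\pi ia}$ for $a\in \QQ$. All embeddings of subfields of $C$ into $\CC$ are supposed to extend this one. We also fix a totally ordered basis of $C$ over $\QQ ^{ab}$. For $c\in C^*$, the argument of the highest non zero coordinate of $c$ is denoted by $\arg c$. Finally we fix a local parameter $t_v\in K$ for each place $v$.\\

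\noindent {\it Formal structures}.\\
Put $\mathcal{Q}=\bigcup _mt^{-1/m}C[t^{-1/m}]$, with the automorphism $\gamma (t^a)=e(a)t^a$. A {\it formal structure} on $V$ is a grading $V=\oplus _{q\in \mathcal{Q}}V_q$ together with $\gamma \in {\rm GL}(V)$ such that $\gamma V_q=V_{\gamma q}$. These are the modules of the group
\[ P=\big(D(\mathcal{Q})\rtimes D(C^*)\big)\times \Ga ,\]
which contains the element $\gamma$ and the exponential torus $D(\mathcal{Q})$. One has $P/P^o=\widehat{\ZZ}$, generated by $\gamma$.

A differential module over $C((t))$ has its solutions in the ring generated by the $t^a$ with $a\in C$, by exponentials indexed by $\mathcal{Q}$ and by $\ell =\log t$. Its solution space is a formal structure, with $\gamma t^a=e(a)t^a$ and $\gamma \ell =\ell +1$. This is an equivalence of tensor categories ([vdP-S], Chapter 3; [vdP-R], Section 4). Thus $G_{K_v,\partial}=P$. The only use of $e$ here is to replace the intrinsic factor $D(C/\ZZ )$ by $D(C^*)$. Since $P$ is the product of $\Ga$ and a reductive group, [vdP-R], Lemma 3.6 gives:

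\begin{fact}\label{local}
For every $P$-module $V$ the pairing $(V^*)^P\times H^1(P,V)\rightarrow C$, $(f,c)\mapsto f(c(\gamma ))$, is perfect. In particular $\Hom (P,\Ga )=C$.
\end{fact}

\noindent {\it Stokes structures}.\\
Let $q=c_qt^{-k}+\cdots$ be a non zero element of $\mathcal{Q}$ of degree $k$. A real number $d$ is a {\it singular direction} for $q$ if $kd\equiv \arg c_q \bmod 2\pi$. If $d$ is singular for $q$ and $q'$, then $q+q'\neq 0$ and $d$ is singular for $q+q'$.

Let $G$ be a linear algebraic group and $\lambda :P\rightarrow G$ a homomorphism. The exponential torus grades $\Lie G$ by $\mathcal{Q}$. Let $U_d$ be the unipotent subgroup whose Lie algebra is the sum of the $(\Lie G)_q$ such that $d$ is singular for $q$. A {\it Stokes datum} ${\bf s}$ in $G$ consists of a {\it formal part} $\lambda$ and of elements $s_d\in U_d$ for $0\leq d<2\pi$. Its monodromy is
\[ \mon ({\bf s})=\lambda (\gamma )s_{d_r}\cdots s_{d_1},\]
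where $d_1<\dots <d_r$ are the directions with $U_d\neq 1$. For $G={\rm GL}(V)$ this is a {\it Stokes structure} on $V$.

The category ${\rm Sto}$ is Tannakian. Let $\Pi '$ be its group. A homomorphism $\Pi '\rightarrow G$ is a solution of (\ref{rel}) in $G$. Its image is the closed subgroup generated by the $A_i,B_i$, the groups $\lambda _v(P)$ and the $s_{v,d}$.

The choice of the directions does not matter much. Let $\mathcal{R}$ be the set of the $\QQ ^{ab}$-linear maps $\varphi$, from the span of the $c_q$ with $q\neq 0$ and $(\Lie G)_q\neq 0$ to $\CC$, such that all $\varphi (c_q)\neq 0$. Each $\varphi \in \mathcal{R}$ defines singular directions, by using the ordinary argument of $\varphi (c_q)$ in place of $\arg c_q$. The next lemma is the invariance of Stokes data under admissible deformations, compare [Bo], [B-Y].

\begin{lemma}\label{move}
Consider the Stokes data whose formal part is $G^o$-conjugate to $\lambda$.\\
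{\rm (1)} For $\varphi$ in some non empty open subset of $\mathcal{R}$, multiplication of consecutive $s_d$'s is a bijection from the data for $\varphi$ to the data for $\arg$.\\
{\rm (2)} For every $\varphi \in \mathcal{R}$ there is a $G^o$-equivariant bijection between the data for $\varphi$ and the data for $\arg$.\\
These bijections preserve the monodromy and the closed subgroup generated by the datum.
\end{lemma}
\begin{proof} Suppose that the arguments of the $c_q$ are slightly changed. A direction $d$ breaks up into nearby directions $d_1<\dots <d_r$. Then $\Lie U_d$ is the direct sum of the $\Lie U_{d_i}$, and these involve disjoint sets of weights. The product map $U_{d_r}\times \dots \times U_{d_1}\rightarrow U_d$ is bijective, as one sees by dividing by a central weight vector and using induction. Let $H\supset \lambda (P)$ be a closed subgroup. The same argument for $H\cap U_d$ shows that $H$ contains a product if and only if it contains the factors. This gives the required bijection, provided that no direction crosses $0$ modulo $2\pi$.

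(1) Let $b_1<\dots <b_n$ be the basis vectors occurring in the $c_q$. Take $\varphi (b_j)=e^{i\epsilon}N^j$ with $\epsilon >0$ small and then $N$ large. All directions increase slightly, and the same holds for nearby $\varphi$.

(2) Put $s_{d+2\pi}=\lambda (\gamma )^{-1}s_d\lambda (\gamma )$. One can then work with any interval $[x,x+2\pi )$. Moving $x$ past $d$ conjugates the monodromy by $s_d$, and this is undone by conjugating the whole datum by $s_d^{-1}$. Hence the data for any $\varphi \in \mathcal{R}$ correspond to the data for all nearby $\varphi$. Finally $\mathcal{R}$ is connected, being the complement of finitely many complex hyperplanes. \end{proof}

In (1) one can choose $\varphi$ with values in $\Qb$ and extend it injectively to any given finite dimensional $\QQ ^{ab}$-subspace of $C$. Applied to coefficients, $\varphi$ then turns finitely generated groups of exponents into exponents over $\Qb$, respecting degrees and the action of $\gamma$.

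We will use the classical correspondence of Birkhoff, Sibuya, Deligne and Malgrange ([vdP-S], Chapters 8, 9, 12; [Ma], Chapter IV). By Lemma \ref{move}, the sign convention for singular directions is immaterial.

\begin{fact}\label{RH}
Let $X$ be a curve over $\CC$ and $S$ a finite ordered set of points with local parameters. Choose a standard system of loops $a_i,b_i$ and of paths to the points of $S$, arriving in the direction $0$. Monodromy and multisummation give a tensor equivalence from the differential modules without singularities outside $S$ to the solutions of {\rm (\ref{rel})} with ${\bf s}_v$ trivial outside $S$. Here the directions are defined by the ordinary argument. The formal part of ${\bf s}_v$ is the formal structure at $v$, with $\gamma t^a=e^{2\pi ia}t^a$ and $\gamma \ell =\ell +2\pi i$.
\end{fact}

\section{Marked groups and their cohomology}

\begin{definition}{\rm A {\it marked group} is a group $G$ with a homomorphism $\iota _v:P\rightarrow G$ for each place $v$, such that almost all $\iota _v$ are trivial in each algebraic quotient of $G$. A {\it morphism} $(G,\iota _v)\rightarrow (G',\iota '_v)$ is a homomorphism $\phi$ together with elements $g_v\in G'(C)$ such that $\iota '_v=g_v(\phi \iota _v)g_v^{-1}$. It is {\it strict} if all $g_v=1$.}\end{definition}

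For a $G$-module $V$ we write $H^1_v(V)$ for $H^1(P,V)$, formed with $\iota _v$, and $V_G$ for the coinvariants. Put $lgl(G,V)=\ker (H^1(G,V)\rightarrow \oplus _vH^1_v(V))$. A surjective morphism becomes strict after conjugating the markings of its source.

Both $\Pi :=G_{K,\partial}$ and $\Pi '$ are marked groups. Theorem \ref{main} says that they are isomorphic as marked groups.

\begin{proposition}\label{coh}
Let $G$ be $\Pi$ or $\Pi '$. For every $G$-module $V$:\\
{\rm (a)} $H^2(G,V)=0$.\\
{\rm (b)} The sequence $H^1(G,V)\rightarrow \oplus _vH^1_v(V)\rightarrow V_G\rightarrow 0$ is exact, where the second map is $(c_v)\mapsto \sum c_v(\gamma )$.\\
{\rm (c)} $lgl(G,V)$ has finite dimension, equal to
\[ (2g-2)\dim V+\sum _v\big(\dim V-\dim V^{\iota _v(P)}+irr_v\big)+\dim V^G+\dim V_G ,\]
where $irr_v=\sum _q\deg q\cdot \dim V_q$ for the grading at $v$.
\end{proposition}
\begin{proof} For $\Pi$ this is essentially known, compare [Ka], Section 2.9. Let $V$ be the solution space of $M$. By [vdP-R], Section 2, one has (a), and $H^1(\Pi ,V)$ and $H^1_v(V)$ are the cokernels of the connection on $M$ and on $K_v\otimes M$. The pairing of Fact \ref{local} becomes $(f,\omega )\mapsto Res_v\langle f,\omega \rangle$.

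Let $S\neq \emptyset$ be finite and contain the singular points, and let $\mathcal{M}$ be the bundle with connection on $U=X\setminus S$ given by $M$. The classes that are trivial at all $v\notin S$ form $H^1_{DR}(U,\mathcal{M})$. A linear form on $\oplus _{v\in S}H^1_v(V)$ which vanishes on these classes is a family of formal horizontal sections $f_v$ of $M^*$ with $\sum Res_v\langle f_v,\omega \rangle =0$ for all $\omega \in H^0(U,\mathcal{M}\otimes \Omega )$. By Serre duality this holds if and only if the $f_v$ come from one section of $\mathcal{M}^*$ over $U$, necessarily horizontal. This proves (b). Deligne's index formula ([De], II.6.21) reads
\[ \dim H^0_{DR}(U,\mathcal{M})-\dim H^1_{DR}(U,\mathcal{M})=(2-2g-\#S)\dim V-\sum irr_v .\]
Together with (b) and $\dim H^1_v(V)=\dim V^{\iota _v(P)}$, it gives (c). We also note that $H^1_{DR}(U,-)$ is right exact, since $U$ is affine.

Now let $V$ be a $\Pi '$-module which is trivial at the places outside $S\neq \emptyset$. The cocycles that are trivial outside $S$ are the solutions of linear equations whose coefficients come from the matrices defining $V$. The ranks of the maps in question do not change if one passes to a countable field of definition of these matrices, and then to $\CC$. By Lemma \ref{move}(1) we may replace the exponents by complex ones and use the ordinary argument. Then Fact \ref{RH} and the first part give (b) and (c), and show that $H^1(\Pi ',-)$ is right exact. Since every class in $H^2(\Pi ',V)$ vanishes in some larger module, (a) follows. \end{proof}

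Let $G$ be a marked group satisfying (a) and (b), with all $lgl(G,V)$ of finite dimension. We say that $G$ is {\it of curve type}. Let $\beta \in lgl(G,V^*)$ be the class of an extension $0\rightarrow C\rightarrow \tilde{V}\rightarrow V\rightarrow 0$, and let $\alpha$ be a cocycle with class in $lgl(G,V)$. By (a), $\alpha$ lifts to a cocycle $\tilde{\alpha}$ in $\tilde{V}$. Write $\alpha \iota _v=dx_v$ and lift $x_v$ to $\tilde{x}_v\in \tilde{V}$. Then $\tilde{\alpha}\iota _v-d\tilde{x}_v\in \Hom (P,\Ga )=C$, and we put
\[ \langle \beta ,\alpha \rangle =\sum _v(\tilde{\alpha}\iota _v-d\tilde{x}_v).\]
This does not depend on $\tilde{\alpha}$, by (b) for the module $C$. It does not depend on the $x_v$, because $\tilde{V}$ splits locally.

\begin{lemma}\label{dual}
The pairing $lgl(G,V^*)\times lgl(G,V)\rightarrow C$ is perfect.
\end{lemma}
\begin{proof} If $\beta \neq 0$, then $C$ maps to $0$ in $\tilde{V}_G$. By (b) there is a cocycle $\tilde{\alpha}$ in $\tilde{V}$ whose class at one chosen place comes from $1\in \Hom (P,\Ga )$ and whose other local classes are $0$. Its image $\alpha$ satisfies $\langle \beta ,\alpha \rangle =1$. Thus $lgl(G,V^*)$ injects into $lgl(G,V)^*$. Now interchange $V$ and $V^*$ and compare dimensions. \end{proof}

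\section{The unipotent radical}

The following theorem is an analogue of the classification of Demushkin groups (see [La]), with the local groups taken into account.

\begin{theorem}\label{unique}
Let $\Pi ,\Pi '$ be any marked groups of curve type. Suppose that their maximal reductive quotients are isomorphic to the same marked group $R$, and that $\dim lgl(\Pi ,V)=\dim lgl(\Pi ',V)$ for all simple $R$-modules $V$. Then $\Pi$ and $\Pi '$ are isomorphic as marked groups.
\end{theorem}

For a marked group $G$, let $\Ext (G)$ be the vector space of the isomorphism classes of the strict marked central extensions $E$ of $G$ by $\Ga$. Let $(\phi ,g_v)$ be a morphism from a group of curve type to $G$. By (a), $\phi$ lifts to a homomorphism $\tilde{\phi}$ into $E$. The marking of $E$ at $v$ equals $c_v\cdot g_v(\tilde{\phi}\iota _v)g_v^{-1}$, with $c_v\in \Hom (P,\Ga )=C$ and almost all $c_v=0$. Put
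\[ \tau _\phi (E)=\sum _vc_v .\]
By (b) this is a well defined linear form on $\Ext (G)$, and $\tau _\phi (E)=0$ if and only if the morphism lifts to a morphism into $E$. The form is compatible with inflation.

\begin{proof} {\it Step 1: the first layer.} Put $W=\prod _VV\otimes lgl(\Pi ,V)^*$, the product over the simple $R$-modules. Mark $G_0=W\rtimes R$ by the markings of $R$. Then
\[ lgl(G_0,V)=\Hom _R(W,V)=lgl(\Pi ,V).\]
Cocycles representing the spaces $lgl(\Pi ,V)$, with their local trivializations, define a morphism $\phi _0:\Pi \rightarrow G_0$. It is surjective. Otherwise some non zero $\alpha \in \Hom _R(W,V)$ vanishes on the intersection of $W$ with the image. The class $\alpha$ is then inflated from $R$ and hence is $0$. In the same way, any choice of isomorphisms $lgl(\Pi ',V)\cong lgl(\Pi ,V)$ gives a surjective morphism $\phi '_0:\Pi '\rightarrow G_0$. We claim that one can achieve $\tau _{\phi '_0}=\tau _{\phi _0}$.

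Restriction to $R$ and the commutator on $W$ identify $\Ext (G_0)$ with the direct sum of $\Ext (R)$ and the space of the $R$-invariant continuous alternating forms on $W$. Every extension of $R$ splits as a group. So on $\Ext (R)$ both linear forms are the sum of the local differences with the splitting, and they agree.

The second summand is spanned by the forms
\[ (w,w')\mapsto \beta (w)(\alpha (w'))-\beta (w')(\alpha (w)),\]
with $\alpha \in \Hom _R(W,V)$ and $\beta \in \Hom _R(W,V^*)$. The corresponding extension is the pull-back of $\tilde{V}\rtimes G_0\rightarrow V\rtimes G_0$ along $(\alpha ,id)$, where $\tilde{V}$ has class $\beta$. By the definitions, $\tau _{\phi _0}$ takes the value $-\langle \beta ,\alpha \rangle$ on it. In particular $\langle \alpha ,\beta \rangle =-\langle \beta ,\alpha \rangle$. So we have to choose the isomorphisms such that they preserve the pairings of Lemma \ref{dual}.

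For $V\not\cong V^*$, choose the isomorphism for $V$ freely and take the dual one for $V^*$. For $V\cong V^*$, the pairing is a non degenerate form on $lgl(\Pi ,V)$. It is alternating if $V$ is orthogonal and symmetric if $V$ is symplectic, and the same holds for $\Pi '$. Two such forms of equal dimension over $C$ are isometric. This proves the claim.

We make $\phi _0$ strict. Every group $G$ between $\Pi$ and $G_0$ is given the marking coming from $\Pi$, and $\tau _G$ denotes the linear form of the projection $\Pi \rightarrow G$. Inflation is injective on $H^1$. Hence, for simple $V$,
\begin{equation}\label{same}
lgl(G_0,V)=lgl(G,V)=lgl(\Pi ,V)=lgl(\Pi ',V).
\end{equation}

\noindent {\it Step 2: one more simple module.} Let $\tilde{G}\rightarrow G$ be groups between $\Pi$ and $G_0$, with kernel a simple module $V$. Let $\phi :\Pi '\rightarrow G$ be a surjective morphism which lifts $\phi '_0$ and satisfies $\tau _\phi =\tau _G$. We show that $\phi$ lifts to a surjective morphism $\psi :\Pi '\rightarrow \tilde{G}$ with $\tau _\psi =\tau _{\tilde{G}}$.

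{\it A lift exists.} If $V=C$, then $\tilde{G}\in \Ext (G)$ and $\tau _\phi (\tilde{G})=\tau _G(\tilde{G})=0$. If $V\neq C$, lift the homomorphism by (a). Its local restrictions differ from the markings of $\tilde{G}$ by cocycles of $P$ in $V$. Since $V_{\Pi '}=0$, these can be removed by (b), using a global cocycle and conjugations by elements of $V$.

{\it Every lift $\psi$ is surjective.} Otherwise its image is the image of a section $\sigma :G\rightarrow \tilde{G}$. The markings of $\tilde{G}$ are then $V$-conjugate to the images under $\sigma$ of those of $G$. The cocycle $x\mapsto x\sigma (\bar{x})^{-1}$ gives a class in $lgl(\tilde{G},V)$ which is the identity on $V$. This contradicts (\ref{same}).

{\it Correction of $\psi$.} For $E\in \Ext (\tilde{G})$, let $N\subset E$ be the preimage of $V$. The $\tilde{G}$-module $\Lie N$ is an extension of $V$ by $C$. Its class $\eta (E)\in H^1(\tilde{G},V^*)$ is linear in $E$. If $\eta (E)=0$, then $N$ is commutative and $V$ lifts to a normal subgroup of $E$, so $E$ is inflated from $G$. Therefore $\tau _{\tilde{G}}-\tau _\psi =\delta \circ \eta$ for a linear form $\delta$ on the image $I$ of $\eta$. We remove $\delta$ by two modifications.

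First multiply $\psi$ by a cocycle $\alpha$ with class in $lgl(\Pi ',V)$, and change the $g_v$ by the local trivializations of $\alpha$. Suppose that $\eta (E)\in lgl(\tilde{G},V^*)$. By (\ref{same}) this class is inflated from $G$. So $V$ acts trivially on $\Lie N$, and $N$ is a $G$-module $\tilde{V}$ with class $\eta (E)$. A lift of $\psi$ to $E$ is then multiplied by a lift $\tilde{\alpha}$ of $\alpha$, and $\tau _\psi (E)$ changes by $-\langle \eta (E),\alpha \rangle$. By Lemma \ref{dual} we can choose $\alpha$ such that the new $\delta$ vanishes on $I\cap lgl(\tilde{G},V^*)$.

Now $\delta$ is the restriction of a linear form on $\oplus _vH^1_v(V^*)$. By Fact \ref{local}, this form is given by a family of elements $z_v\in V$, with $z_v$ invariant under the marking $\iota _v$ of $\tilde{G}$. Replacing $g_v$ by $z_vg_v$ gives again a morphism. For any $E$, it changes $c_v$ by the commutator in $E$ of lifts of $z_v$ and $\iota _v(\gamma )$. Up to a universal sign, this commutator is the value at $z_v$ of $\eta (E)(\iota _v(\gamma ))\in V^*$. With the right sign for the $z_v$ we obtain $\delta =0$.\\

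\noindent {\it Step 3: the limit.} Consider the pairs $(G,\phi )$ as in Step 2, ordered by lifting. The limit of a chain is again such a pair, because $\Ext$ turns projective limits into direct limits. Take a maximal pair. The kernel of $\Pi \rightarrow G$ is unipotent. If it is not trivial, then it has a quotient which is a simple $\Pi$-module, and Step 2 applies. Hence $G=\Pi$, and we have a surjective morphism $\phi :\Pi '\rightarrow \Pi$ with unipotent kernel.

Suppose that this kernel has a simple quotient $V$. The resulting extension of $\Pi$ by $V$ splits, by (a). This produces a class in $H^1(\Pi ',V)$ which is not inflated from $\Pi$. However, the two spaces $H^1$ have the same subspace $lgl$ by (\ref{same}), and the same image in $\oplus _vH^1_v(V)$ by (b). Thus $\phi$ is an isomorphism. \end{proof}

\section{Finite and abelian differential equations}

From now on $\Pi =G_{K,\partial}$ and $\Pi '$ is the group of ${\rm Sto}$. Let $R$ and $R'$ be their maximal reductive quotients. By Proposition \ref{coh} and Theorem \ref{unique}, it remains to prove that $R\cong R'$ as marked groups.

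\subsection{The group of components}

One has $\Pi /\Pi ^o=\pi :={\rm Gal}(\overline{K}/K)$. The group $\Pi '/\Pi '^o$ is the projective limit of the profinite completions of the groups
\[ \Gamma _S=\langle a_i,b_i,\gamma _v\ (v\in S)\ |\ \prod [a_i,b_i]\prod \gamma _v=1\rangle ,\]
with $S$ a finite set of places. We identify the two by a compactness argument, as in [Do].

Let $F$ be a finite quotient of $\pi$, belonging to a cover $Y\rightarrow X$, and let the finite set $S$ contain the branch points. Choose a countable algebraically closed field of definition $C_1\subset C$ for these data and the $t_v$, $v\in S$. Choose an embedding $C_1\rightarrow \CC$, a standard system of loops and paths as in Fact \ref{RH}, and a point of $Y$ above the base point. This gives elements $a_i,b_i\in F$. By continuation along the paths, it also gives $K$-embeddings $\epsilon _v$ of $C(Y)$ into $\bigcup _mC((t_v^{1/m}))$, for $v\in S$.

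The tuples obtained from all possible choices form a finite non empty set. These sets form a projective system in $(F,S)$, and we fix an element of the limit. It consists of $a_i,b_i\in \pi$ and of embeddings $\epsilon _v$ of $\overline{K}$. We choose the marking $\iota _v$ of $\Pi$ by an embedding of universal Picard--Vessiot rings which extends $\epsilon _v$. Let $\gamma _v\in \pi$ be the image of $\iota _v(\gamma )$.

These elements define a surjection from $\widehat{\Gamma}_S$ onto the \'etale fundamental group of $X\setminus S$. The two groups are finitely generated and abstractly isomorphic, so this surjection is an isomorphism. {\it Thus $\pi$ is the group of components of both $\Pi$ and $\Pi '$, with the same markings. For each $(F,S)$ this identification is the one given by Fact {\rm \ref{RH}} for some complex embedding.} That embedding extends to any larger countable subfield of $C$.

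\subsection{Splitting the reductive quotient}

\begin{lemma}\label{split}
$R^o=T\times \prod G_i$, where the $G_i$ are simply connected almost simple groups and $T=D(\mathcal{X})$ for a $\QQ$-vector space $\mathcal{X}$. The same holds for $R'$.
\end{lemma}
\begin{proof} Let $R_1$ be an algebraic quotient. Let $G\rightarrow R_1^o$ be the isogeny given by the $n$th power map on the connected centre and by the simply connected cover of the derived group. It suffices to show that $\Pi ^o\rightarrow R_1^o$ and $\Pi '^o\rightarrow R_1^o$ lift to $G$. Indeed, $R^o$ is then the projective limit of such groups $G$, for all $R_1$ and all $n$.

For $\Pi$, pass to the finite extension of $K$ given by $R_1/R_1^o$. It is a $C_1$-field, so the equation can be given by a matrix with values in $\Lie R_1^o=\Lie G$. This matrix defines the lift.

For $\Pi '$, write $R_1=R_1^oF_1$ with $F_1$ a finite subgroup (Borel--Serre). Then $G\rtimes F_1\rightarrow R_1$ is surjective with finite kernel. The exponential tori lift uniquely, since $\mathcal{Q}$ is a $\QQ$-vector space. The Stokes maps lift as well. Lift the $A_i$, the $B_i$ and the formal monodromies arbitrarily. Then (\ref{rel}) holds up to an element of the kernel. This is corrected by the formal monodromy at a place that has not been used. \end{proof}

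The group $\pi$ permutes the $G_i$ with finite orbits. For each orbit, divide $R$ by $T$ and by the factors outside the orbit. The result is a marked extension of $\pi$ which we call an {\it atom} of $R$. Put $Z=R/\prod G_i$. Then $R$ is the fibre product over $\pi$ of $Z$ and of all the atoms.

An {\it isomorphism over $\pi$} will mean an isomorphism of marked groups which is the identity on $\pi$ and has all $g_v$ in the identity component. Such isomorphisms can be combined in a fibre product. So we have to match $Z$ with $Z'$, and the atoms of $R$ with those of $R'$.

\subsection{The torus part}

\begin{proposition}\label{torus}
$Z$ and $Z'$ are isomorphic over $\pi$.
\end{proposition}
\begin{proof} (1) {\it The character groups.} Let $H$ be an open normal subgroup of $\pi$, with curve $Y$. Let $Ch(Y)$ be the group of the characters of the preimage of $H$ in $\Pi$. Then $\mathcal{X}$ is the direct limit of the $Ch(Y)$. A place $w$ of $Y$ with ramification index $m$ gives the open subgroup $P_w\subset P$ of index $m$, which contains $\gamma _w=\gamma ^m$. There is an exact sequence
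\[ 0\rightarrow Ch_0(Y)\rightarrow Ch(Y)\rightarrow \oplus _w\Hom (P_w,\Gm )\rightarrow C^*,\]
where the last map is $(\chi _w)\mapsto \prod \chi _w(\gamma _w)$. Indeed, this says that polar parts belong to a differential form on $Y$ if and only if their residues have sum zero. Here $Ch_0(Y)$ is the group of the line bundles with regular connection. It is an extension of $Jac(Y)(C)$ by $H^0(Y,\Omega )$.

For $\Pi '$ one has the same sequence, with $Ch'_0(Y)=\Hom (H_1(Y,\ZZ ),C^*)$. Indeed, a character is trivial on the conjugates of the groups $U_d$. So it consists of a character of the fundamental group of the punctured surface $Y$ and of an arbitrary $\gamma _w$-invariant exponent at each puncture $w$.

A simple $\QQ [\pi /H]$-module which does not occur in $H^1(Y,\QQ )$ occurs neither in $Ch_0(Y)\otimes \QQ$ nor in $Ch'_0(Y)\otimes \QQ$. If it does occur in $H^1(Y,\QQ )$, then it has multiplicity $|C|$ in both. For $Ch_0(Y)$ this holds because its central idempotent cuts out a non zero abelian subvariety of $Jac(Y)$, hence a non zero $C$-subspace of $H^0(Y,\Omega )$.

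Discrete $\QQ [\pi ]$-modules are semisimple. In the limit we therefore find a $\pi$-isomorphism $\mathcal{X}\cong \mathcal{X}'$ which commutes with the restrictions to $P^o$ at all places. We use it to identify $T$ with $T'$.

\smallskip
\noindent (2) {\it The extensions.} Let $N=(Z\times _\pi Z')/T$, with $T$ embedded diagonally. This is an extension of $\pi$ by $T$. By (1), its markings $\mu _v$ factor through $P/P^o$. We need a section $\sigma :\pi \rightarrow N$ such that $\sigma (\gamma _v)$ is $T(C)$-conjugate to $\mu _v(\gamma )$ for all $v$. The preimage of $\sigma (\pi )$ is then the graph of the required isomorphism.

Since $\mathcal{X}$ is a direct sum of modules of finite dimension, we may assume that it has finite dimension. Let $\Lambda$ be a $\pi$-stable lattice in it. Put $\Lambda _n=\frac{1}{n!}\Lambda$, and let $N_n$ be the quotient of $N$ which is an extension of $\pi$ by the torus $T_n=D(\Lambda _n)$.

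In positive degrees, $T_n(C)$ has the same cohomology as its torsion subgroup $\Theta$. Since $\pi$ has cohomological dimension 1, the extension $N_n$ has a section $\sigma _0$. Poincar\'e duality on the punctured surfaces gives the exact sequence
\[ H^1(\pi ,\Theta )\rightarrow \oplus _vH^1(\widehat{\ZZ},\Theta )\rightarrow \Theta _\pi =\Hom (\Lambda _n^\pi ,\mu _\infty )\rightarrow 0 .\]
The kernel of the first map lies in some $H^1(\Gamma _S,\Theta )$, and so it is an Artinian group.

The differences between the $\mu _v$ and $\sigma _0$ give an element of the middle term. Let $\chi \in \Lambda _n^\pi$, extended to a character of $N_n$ which is trivial on $\sigma _0(\pi )$. The image of our element in $\Theta _\pi$ takes the value $\prod _v\chi (\mu _v(\gamma ))$ on $\chi$. The pull-back of $\chi$ to $Z\times _\pi Z'$ is the quotient of a character of $Z$ by a character of $Z'$. By the sequences in (1) for $Y=X$, the product equals 1.

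Hence $N_n$ has sections with the required local property. Their $T_n(C)$-conjugacy classes form a torsor under an Artinian group. By the Mittag-Leffler condition there is a compatible system of classes. It lifts to a compatible system of sections, since $T_{n+1}(C)\rightarrow T_n(C)$ is surjective. For fixed $v$, the conjugating elements in $T_n(C)$ form a coset of a closed subgroup. So they too can be chosen compatibly. \end{proof}

\section{Semisimple differential equations}

Let $G$ be a linear algebraic group such that $G^o$ is semisimple and $G/G^o=F$ is a quotient of $\pi$, with curve $Y$. Let homomorphisms $\lambda _v:P\rightarrow G$ be given which lift the markings of $F$ and are trivial outside a finite set $S$. Consider the surjections $\phi :\Pi \rightarrow G$ over $F$ such that $\phi \iota _v$ is $G^o$-conjugate to $\lambda _v$ for all $v$. Let $n(\Pi )$ be the cardinality of the set of their $G^o$-conjugacy classes, and define $n(\Pi ')$ similarly.

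\begin{proposition}\label{count}
$n(\Pi )=n(\Pi ')$.
\end{proposition}

The difficulty is that these numbers can be finite and non zero, because of rigid equations, whereas $e$ has nothing to do with the exponential function. We first separate the eigenvalues of the formal monodromies from the other data.

Each $\lambda _v$ factors through a group $P_v=(D(\mathcal{Q}_v)\rtimes D(J))\times \Ga$, with finitely generated subgroups $\mathcal{Q}_v\subset \mathcal{Q}$ and $J\subset C^*$. The groups $P_v$ and $G$ are defined over $\Qb$. After conjugation by $G^o$, the same holds for the maps $P_v\rightarrow G$. Indeed, homomorphisms of a reductive group into $G$ are rigid, and the reductive centralizer has finitely many nilpotent orbits. By the Jacobson--Morozov theorem in this centralizer, rescaling $\Ga$ does not change the $G^o$-conjugacy class of $\lambda _v$.

Let $C'$ be an algebraically closed field containing $\Qb$. An injection $j:J\rightarrow C'^*$ which is the identity on torsion gives formal parts in $G(C')$. Let $N'(C',j)$ be the number of classes of generating solutions of (\ref{rel}) in $G(C')$ with these formal parts and with the given images in $F$. The directions remain those of the $\mathcal{Q}_v$. Then $n(\Pi ')=N'(C,id)$.

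Let $C_1\subset C$ be a countable algebraically closed field over which $X$, $Y$, $S$ and the $t_v,\mathcal{Q}_v$ for $v\in S$ are defined. Suppose also that $J\subset C_1^*$ and $e^{-1}(J)\subset C_1/\ZZ$. For $C'\supset C_1$, an injection $j:J\rightarrow C'/\ZZ$ which is $e^{-1}$ on torsion gives a $G$-connection over $C'((t_v))$ for each $v\in S$. We call it the {\it model} at $v$. Let $N(C',j)$ be the number of isomorphism classes of the $G$-torsors with connection on $(X\setminus S)_{C'}$ such that:\\
(i) the quotient by $G^o$ is identified with $Y$,\\
(ii) at $v\in S$ there is a formal isomorphism with the model, compatible with $\epsilon _v$,\\
(iii) the differential Galois group is $G$.\\
Then $n(\Pi )=N(C,e^{-1})$.

\subsection{Change of the constants}

We need a well known remark. {\it There are finitely many $G^o$-modules such that no proper closed subgroup of $G^o$ acts irreducibly on all of them.} Take the simple factors $\mathfrak{g}_i$ of $\Lie G$ and the $\mathfrak{g}_i\otimes \mathfrak{g}_k$ with $i\neq k$. Take also, for each $i$, a simple module of the adjoint group of $\mathfrak{g}_i$ whose dimension exceeds the Jordan constant of ${\rm GL}(\mathfrak{g}_i)$. Suppose that $H$ is irreducible on all these. Then the $\mathfrak{g}_i$ are pairwise non isomorphic simple $H$-modules, so $\Lie H$ is a sum of some of them. If $\mathfrak{g}_i$ is missing, then $H$ has finite image in its adjoint group. This contradicts Jordan's theorem. We call these modules the {\it test modules}.

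Part (2) of the next proof is in the spirit of the constructibility results of Singer [Sg] and of Berkenbosch and van der Put [B-vdP].

\begin{lemma}\label{const}
Let $j$ be defined over $C_1$. Either $N(C',j)=N(C_1,j)$ for all algebraically closed $C'\supset C_1$, or $N(C',j)=|C'|$ for all of them. The same holds for $N'$.
\end{lemma}
\begin{proof} For $N'$, the solutions of (\ref{rel}) form a variety over $C_1$. By the test modules, the generating solutions form an open subset. The group $G^o$ acts on it with finite stabilizers. So either the orbits are the components of this subset, or there are $|C'|$ orbits.

Now consider $N$. Extension of the constants preserves Galois groups and is injective on isomorphism classes. Suppose that some object $\mathcal{E}$ does not come from $C_1$. It is defined over the algebraic closure $L$ of the field of fractions of a finitely generated $C_1$-domain $\mathcal{B}$. We spread it out to a family $\mathcal{E}_b$ over $\mathcal{B}$. Choose $G\subset {\rm GL}_n$ and extend the associated vector bundle over $X_{\mathcal{B}}$. We enlarge $\mathcal{B}$ inside $L$ whenever necessary.

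\smallskip
\noindent (1) {\it The formal isomorphisms are defined over $\mathcal{B}((t))$.} Let $A_0$ be the matrix of the model for the derivation $t\frac{d}{dt}$, and put $\nabla h=t\frac{dh}{dt}-[A_0,h]$. By the formal classification, $\nabla$ is injective on the matrices of sufficiently high order. On those matrices it also has a $C_1$-linear right inverse which lowers the order by a bounded amount.

Write the formal isomorphism as $hh_1$, where $h_1$ is a long truncation of it. We may assume that $h_1\in {\rm GL}_n(\mathcal{B}((t)))$. Then $\nabla (h-1)=-ha$, where $a$ has entries in $\mathcal{B}[[t]]$, and $a$ and $h-1$ have arbitrarily high order. This determines the coefficients of $h$ recursively and shows that they lie in $\mathcal{B}$.

Compatibility with the $G$-structure and with $\epsilon _v$ is expressed by identities, and these specialize. Thus all $\mathcal{E}_b$ satisfy (i) and (ii). Moreover, the formal isomorphisms and their inverses have poles of order bounded independently of $b$.

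\smallskip
\noindent (2) {\it After localizing $\mathcal{B}$, all $\mathcal{E}_b$ satisfy} (iii). A test module gives a family of bundles with meromorphic connection on $Y$, whose geometric generic member is irreducible. The degree of an invariant subbundle of a member is minus the sum of the residues of its determinant.

These residues belong to a finite set independent of $b$. Indeed, a rank one submodule of an exterior power of the model is the image of one of finitely many rank one modules. The corresponding spaces of homomorphisms have finite dimension, so their non zero elements have finitely many orders. By (1), the lattices of the members lie at bounded distance from a fixed lattice of the model.

Hence the invariant subbundles are parametrized by a closed subscheme of a Quot scheme of finite type. The set of the $b$ with a reducible member is therefore constructible, and it does not contain the generic point.

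\smallskip
\noindent (3) By (1), the isomorphisms $\mathcal{E}_b\rightarrow \mathcal{E}_{b'}$ have poles of bounded order. So isomorphism is a constructible relation on ${\rm Spec}\,\mathcal{B}$, defined over $C_1$. Suppose that some class over some $C'$ is Zariski dense. It contains a $C_1$-valued point $b$. The class of $b$ is then dense and defined over $C_1$, so it contains the generic point. This means that $\mathcal{E}$ comes from $C_1$, contrary to our assumption.

Thus no class is dense. An irreducible variety over $C'$ is not a union of fewer than $|C'|$ proper closed subsets. Hence $N(C',j)\geq |C'|$, and the opposite inequality is clear. \end{proof}

\subsection{Change of the eigenvalues}

The group ${\rm Aut}(\CC /\Qb )$ acts in two ways on the abstract group $\CC ^*$. It acts directly, and it acts through $\CC /\ZZ \cong \CC ^*$, $a\mapsto e^{2\pi ia}$. Both actions fix the roots of unity. The next lemma is a form of Simpson's argument [Si] that sets which are algebraic for both structures consist of torsion cosets. See also [Bu-W] and [BLW].

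We use two results. {\it Gelfond--Schneider}: if $b$ and $e^{2\pi ib}$ are algebraic, then $b\in \QQ$. {\it Ax} [Ax]: let $f_1,\dots ,f_n$ be holomorphic functions on a connected manifold, with Jacobian matrix of rank $m$, such that no non trivial $\ZZ$-linear combination of them is constant. Then the $f_k$ and the $e^{f_k}$ generate a field of transcendence degree $\geq n+m$ over $\CC$.

\begin{lemma}\label{trans}
The group generated by the two actions is transitive on the multiplicatively independent tuples in $(\CC ^*)^n$.
\end{lemma}
\begin{proof} Consider an orbit of independent tuples $x=e^{2\pi ia}$. Let $m$ be the maximum, over the orbit, of the transcendence degrees of $\QQ (x)$ and of $\QQ (a)$. Take a point where it is attained, and take the $\Qb$-Zariski closure of $x$ or of $a$ accordingly. All generic points of this variety belong to the orbit. On the other side of the exponential map, each of them lies in a $\Qb$-variety of dimension $\leq m$. There are only countably many such varieties.

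By Baire's theorem we obtain a connected submanifold $\Delta \subset \CC ^n$ of dimension $m$ and irreducible $\Qb$-varieties $Y_1\supset \Delta$ and $Y_2\supset e^{2\pi i\Delta}$ of dimension $m$. The very general points of $\Delta$ give points of the orbit.

Suppose that $m<n$. Since $2m<n+m$, Ax's theorem gives a non trivial combination $\sum k_la_l$, with $k_l\in \ZZ$, which has a constant value $b$ on $\Delta$. It is then constant on $Y_1$, so $b$ is algebraic. Further $\prod x_l^{k_l}=e^{2\pi ib}$ on $Y_2$, so this number is algebraic too. Hence $b\in \QQ$, which contradicts the independence.

Thus $m=n$, and the orbit contains a tuple of algebraically independent numbers. All such tuples are conjugate under ${\rm Aut}(\CC /\Qb )$. \end{proof}

\begin{lemma}\label{indep}
$N'(\CC ,j)$ does not depend on $j$.
\end{lemma}
\begin{proof} Write $J$ as the product of its torsion subgroup and $\ZZ ^n$. Then $j$ is a multiplicatively independent $n$-tuple. The number $N'(\CC ,j)$ is invariant under the direct action, applied to the solutions of (\ref{rel}).

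Choose a curve $X_0$ of genus $g$ over $\Qb$, with $\#S$ points and local parameters over $\Qb$, and choose a standard system of loops and paths. The given elements of $F$ define a cover $Y_0$ of $X_0$, which is defined over $\Qb$. Replace the $\mathcal{Q}_v$ by groups of exponents over $\Qb$, as explained after Lemma \ref{move}. By that lemma and Fact \ref{RH}, $N'(\CC ,j)$ is the number of the $G$-connections on $X_0$ satisfying (i)--(iii), for the models given by $\frac{1}{2\pi i}\log j:J\rightarrow \CC /\ZZ$. All other data in this count are defined over $\Qb$. Letting ${\rm Aut}(\CC /\Qb )$ act on the connections, we find invariance under the second action. Now apply Lemma \ref{trans}. \end{proof}

\noindent {\it Proof of Proposition} \ref{count}. Embed $C_1$ into $\CC$ as in Subsection 5.1, for the pair $(F,S)$. Let $j$ be the map $e^{-1}:J\rightarrow C_1/\ZZ \subset \CC /\ZZ$. By Fact \ref{RH} and Lemma \ref{move}(2) one has $N(\CC ,j)=N'(\CC ,e^{2\pi ij})$. By Lemma \ref{indep} this equals $N'(\CC ,id)$.

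In the first alternative of Lemma \ref{const} the value at $\CC$ is countable, and in the second one it is not. So the same alternative holds for $N(-,j)$ and for $N'(-,id)$. Therefore $N(C,j)=N'(C,id)$. \hfill $\Box$

\subsection{Proof of Theorem \ref{main}}

Let $\mathcal{A}$ be an atom of $R$ or of $R'$. It has the form $G\times _F\pi$, where $G$ is an algebraic quotient into which $\mathcal{A}^o$ injects. Thus $n(\Pi )$ counts the $\mathcal{A}^o$-conjugacy classes of the surjections $\Pi \rightarrow \mathcal{A}$ over $\pi$ which respect the $\mathcal{A}^o$-classes of the markings.

Let $O$ be the group of the automorphisms of $\mathcal{A}$ which are the identity on $\pi$ and preserve these classes, modulo conjugation by $\mathcal{A}^o$. It acts freely on the set that is counted. Its orbits correspond to the kernels of the surjections. By Lemma \ref{split} they therefore correspond to the atoms of $R$ that are isomorphic to $\mathcal{A}$ over $\pi$.

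The group $O$ is finite. Indeed, $\mathcal{A}^o$ has a finite outer automorphism group. An automorphism which is trivial on $\mathcal{A}^o$ and on $\pi$ is a cocycle of $\pi$ in the finite centre of $\mathcal{A}^o$. For $v\notin S$ the marking commutes with $\mathcal{A}^o$, so the cocycle vanishes on $\gamma _v$. It therefore factors through the finitely generated group $\widehat{\Gamma}_S$.

By Proposition \ref{count}, $R$ and $R'$ have the same number of atoms of each isomorphism type. Together with Proposition \ref{torus} this gives an isomorphism of marked groups $R\cong R'$. By Proposition \ref{coh}, the groups $\Pi$ and $\Pi '$ are of curve type, and the dimensions of their spaces $lgl$ agree on $R$-modules. Theorem \ref{unique} now yields $\Pi \cong \Pi '$. \hfill $\Box$

\section{Consequences}

\begin{corollary}
Let $K_1,K_2$ be function fields in one variable over $C$, and let any bijection between their places be given. There is an isomorphism $G_{K_1,\partial}\cong G_{K_2,\partial}$ which matches the decomposition groups of corresponding places, up to conjugation, if and only if $K_1$ and $K_2$ have the same genus.
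\end{corollary}
\begin{proof} For equal genus, transport the order of the places by the bijection. The two categories ${\rm Sto}$ then coincide. Conversely, the trivial module has $\dim lgl=2g$. \end{proof}

\begin{corollary}
Let $G$ be any linear algebraic group over $C$. For each place $v$, let a conjugacy class of homomorphisms $G_{K_v,\partial}\rightarrow G$ be given, trivial for almost all $v$. There is a Picard--Vessiot extension of $K$ with group $G$ and with these local homomorphisms if and only if {\rm (\ref{rel})} has a solution in $G$ which has its formal parts in the given classes and generates a Zariski dense subgroup.
\end{corollary}
\begin{proof} Both statements say that the marked group $\Pi \cong \Pi '$ has a surjection onto $G$ with the given local classes. \end{proof}

\begin{corollary}\label{rs}
Let $S\subset X$ be finite, possibly empty. The regular singular connections on $X\setminus S$ form a tensor category equivalent to that of the $C$-linear representations of $\Gamma _S$. The equivalence can be chosen such that, for every $v\in S$, the action of $\gamma _v$ is the formal monodromy at $v$ defined by $e$.
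\end{corollary}
\begin{proof} These are the objects whose formal structure has trivial grading at all places and is trivial outside $S$. Under $\Phi$ they correspond to the objects of ${\rm Sto}$ with the same property, and those have no Stokes maps. \end{proof}

Let $\alpha$ be an automorphism of the abstract group $C^*$, and let $x=x_sx_u$ be the Jordan decomposition of an element of a linear algebraic group. Put $\alpha (x)=\alpha (x_s)x_u$. Here $\alpha (x_s)$ is the element which acts by $\alpha (c)$ on the $c$-eigenspace of $x_s$, in every representation.

\begin{corollary}
There is a $C$-linear tensor autoequivalence of the category of the representations of $\Gamma _S$ which replaces the action of each $\gamma _v$ by its transform under $\alpha$. In particular, let $\mathcal{C}_1,\dots ,\mathcal{C}_n$ be conjugacy classes of any linear algebraic group $G$ over $C$. The number of conjugacy classes of the Zariski dense solutions of
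\[ [A_1,B_1]\cdots [A_g,B_g]\,x_1\cdots x_n=1,\qquad x_i\in \mathcal{C}_i,\]
does not change if the $\mathcal{C}_i$ are replaced by the $\alpha (\mathcal{C}_i)$.
\end{corollary}
\begin{proof} Compose the equivalence of Corollary \ref{rs} for $\alpha \circ e$ with the inverse of the one for $e$. \end{proof}

\bigskip
{\bf References}\\
\noindent [Ax] J.~Ax -- {\it On Schanuel's conjectures} -- Ann. of Math. 93:252-268, 1971.\\
\noindent [BHHW] A.~Bachmayr, D.~Harbater, J.~Hartmann and M.~Wibmer -- {\it The differential Galois group of the rational function field} -- arXiv:2004.05906.\\
\noindent [B-W] J.~Bell and M.~Wibmer -- {\it A Gasch\"utz Lemma for linear algebraic groups with applications to the Riemann-Hilbert correspondence} -- arXiv:2610.38919.\\
\noindent [B-vdP] M.~Berkenbosch and M.~van der Put -- {\it Families of linear differential equations on the projective line} -- S\'eminaires et Congr\`es 13:39-68, 2006.\\
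\noindent [Bo] P.~Boalch -- {\it Geometry and braiding of Stokes data; fission and wild character varieties} -- Ann. of Math. 179:301-365, 2014.\\
\noindent [B-Y] P.~Boalch and D.~Yamakawa -- {\it Twisted wild character varieties} -- preprint, 2015.\\
\noindent [BLW] N.~Budur, L.A.~Lerer and H.~Wang -- {\it Absolute sets of rigid local systems} -- arXiv:2104.00168.\\
\noindent [Bu-W] N.~Budur and B.~Wang -- {\it Absolute sets and the Decomposition Theorem} -- arXiv:1702.06267.\\
\noindent [De] P.~Deligne -- {\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers} -- Lecture Notes in Math. 163, Springer, 1970.\\
\noindent [Do] A.~Douady -- {\it D\'etermination d'un groupe de Galois} -- C. R. Acad. Sci. Paris 258:5305-5308, 1964.\\
\noindent [F-W] R.~Feng and M.~Wibmer -- {\it Differential Galois groups, specializations and Matzat's conjecture} -- arXiv:2209.01581.\\
\noindent [Ka] N.M.~Katz -- {\it Exponential sums and differential equations} -- Annals of Math. Studies 124, 1990.\\
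\noindent [La] J.P.~Labute -- {\it Classification of Demushkin groups} -- Canad. J. Math. 19:106-132, 1967.\\
\noindent [Ma] B.~Malgrange -- {\it \'Equations diff\'erentielles \`a coefficients polynomiaux} -- Progress in Math. 96, Birkh\"auser, 1991.\\
\noindent [vdP-R] M.~van der Put and M.~Reversat -- {\it A local--global problem for linear differential equations} -- arXiv preprint, November 2007.\\
\noindent [vdP-S] M.~van der Put and M.F.~Singer -- {\it Galois theory of linear differential equations} -- Grundlehren 328, Springer, 2003.\\
\noindent [S-W] T.~Serafini and M.~Wibmer -- {\it The regular singular inverse problem in differential Galois theory} -- arXiv:2501.07993.\\
\noindent [Si] C.~Simpson -- {\it Subspaces of moduli spaces of rank one local systems} -- Ann. Sci. \'Ecole Norm. Sup. 26:361-401, 1993.\\
\noindent [Sg] M.F.~Singer -- {\it Moduli of linear differential equations on the Riemann sphere with fixed Galois groups} -- Pacific J. Math. 160:343-395, 1993.\\
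\noindent [W1] M.~Wibmer -- {\it Regular singular differential equations and free proalgebraic groups} -- arXiv:2209.01764.\\
\noindent [W2] M.~Wibmer -- {\it A remark on torsors under affine group schemes} -- arXiv preprint, 2022.

\end{document}
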